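# Best rational approximations need not lie on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** McKinnon conjectured in 2007 that the best rational approximations to a rational point on a projective variety can be found on a curve. We disprove this conjecture over every number field, already for smooth surfaces. The same surfaces disprove the weaker conjecture of Lehmann, McKinnon and Satriano. We also construct smooth Fano hypersurfaces, in every dimension at least three, whose approximation constant is strictly smaller than the infimum over curves. On rational threefolds the ratio between these two quantities is unbounded. All results are unconditional.

## 1. Introduction

Let $X$ be a projective variety over a number field $k$. Fix an ample divisor $L$, a point $x\in X(k)$ and a place $v$ of $k$. Write $h_L$ for the logarithmic height and put $\lambda(P)=-\log \operatorname{dist}_v(x,P)$, both normalized relative to $k$ as in [MR16].

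The *approximation constant* of a sequence of distinct rational points $P_i\to x$ is $\limsup h_L(P_i)/\lambda(P_i)$. For a closed subset $V\subseteq X$, the infimum of these constants over sequences in $V(k)$ is

$$\alpha(V)=\alpha_x(L|_V)=\liminf_{P\to x,\ P\in V(k)\setminus\{x\}}\frac{h_L(P)}{\lambda(P)}.$$

It is $\infty$ if there is no such sequence. Smaller values mean better approximations.

The central conjecture about this invariant is McKinnon's "curve of best approximation" conjecture.

**Coba conjecture** ([McK07, Conjecture 2.7], [LMS, Conjecture 1.2]). *If $X$ is smooth and $\alpha(X)<\infty$, then $\alpha(X)=\alpha(C)$ for some curve $C\subseteq X$.*

The original formulation assumes instead that $x$ lies on a rational curve defined over $k$. All our examples satisfy both hypotheses.

**Near-Coba conjecture** ([MMS, Conjecture 2.5]). *Under the same hypotheses, there is a curve $C$ such that $\alpha(C)$ is at most the approximation constant of every Zariski dense sequence.*

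The version in [LMS, §1] asks only for a proper subvariety in place of $C$. For surfaces the two versions coincide.

### Previous results

The Coba conjecture has been proved in the following cases:

- projective spaces and many split rational surfaces, by McKinnon [McK07] and Castañeda [Ca];
- split cubic surfaces, by McKinnon and Roth [MR16];
- smooth cubic hypersurfaces containing a rational line, with the hyperplane class, by McKinnon [McK23];
- a class of split toric varieties, by Huang [Hu];
- points in the open orbit of adjoint wonderful compactifications of types $A$ and $C$, by Manon, McKinnon and Satriano [MMS].

Vojta's conjecture implies the Coba conjecture for all smooth surfaces with trivial Galois action on the Picard group [LMS]. There are further conditional results for toric varieties [MS]. To my knowledge, no counterexample to either conjecture was known.

### New results

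**Theorem A.** *Over every number field $k$ there are a smooth projective geometrically rational surface $X$ and a point $x\in X(k)$ such that, for every place $v$ and every ample $L$,*

$$\alpha(X)=-K_X\cdot L<\alpha(C)\qquad\text{for every curve }C\subset X.$$

*Sequences with approximation constant $\alpha(X)$ exist, and all of them are Zariski dense. Hence the Coba conjecture and both versions of the near-Coba conjecture are false.*

Over $\mathbb Q$, one may take the Châtelet surface

$$y^2+z^2=t^3+3t,$$

blown up at the point $y=z=t^2+3=0$. The point $x$ is the singular point of the fibre $t=\infty$. Dimension two is the smallest possible. Replacing two squares by $n$ squares disproves the two displayed conjectures in every dimension $n\ge2$ (§3.5).

In Theorem A, $\alpha(X)$ is still the infimum of the numbers $\alpha(C)$. One might hope to repair the conjecture by asking only for this. That statement fails on a smooth quartic threefold.

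**Theorem B.** *For every $k$, $v$ and $n\ge3$, there are a smooth Fano hypersurface $X\subset\mathbb P^{n+1}$ of degree $n+1$ and a point $x\in X(k)$ such that, for $L=-K_X=\mathcal O(1)$,*

$$\alpha(X)=\frac{n+1}{n},\qquad \min_{C}\alpha(C)=\frac{n+1}{2}.$$

*Moreover, a closed subset $V$ satisfies $\alpha(V)=\alpha(X)$ if and only if it contains the tangent hyperplane section at $x$.*

These varieties have geometric Picard group $\mathbb Z$. So triviality of the Galois action on the Picard group does not rescue the conjecture in dimension at least three. Nor can curves be replaced by subvarieties of any fixed dimension.

Finally, curves do not determine $\alpha(X)$ even up to a factor depending on the dimension.

**Theorem C.** *For every $k$, $v$ and $R>0$, there are a smooth projective $k$-rational threefold $X$, a point $x\in X(k)$ and an ample $L$ such that $0<\alpha(X)<\infty$ and $\alpha(C)\ge R\,\alpha(X)$ for every curve $C\subset X$.*

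The examples depend on the arithmetic of $k$. We do not decide whether the conjecture holds for a given $(X,x,L)$ after a sufficiently large extension of $k$.

## 2. Preliminaries

If $u_1,\dots,u_r$ generate the maximal ideal $\mathfrak m_x$, then near $x$ we have

$$\lambda(P)=-\log\max_i|u_i(P)|_v+O(1)$$

[MR16, §2]. We use the standard properties of heights. In particular, the height of an effective divisor is bounded below away from its support, and $h(u)\ge-\log|u|_v$ for $u\in k^*$. The lower bounds obtained from these two facts are instances of the Liouville method of [MR16].

The constant $\alpha$ of a finite union is the minimum over its members, so we only need to consider integral curves $C$. Suppose $\alpha(C)<\infty$. Then $C(k)$ is infinite and $C$ is geometrically integral. By Faltings' theorem and the approximation theorem on elliptic curves [Se, §7.3], its normalization has the form $\varphi:\mathbb P^1_k\to C$.

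For a closed point $q$ above $x$, put

$$m_q=\min_i\operatorname{ord}_q(\varphi^*u_i),\qquad e_q=[k(q):k],\qquad r_q=\min(2,e_q).$$

McKinnon and Roth deduce from the theorems of Roth and Dirichlet that

$$\alpha(C)=\min_q\frac{L\cdot C}{r_qm_q},\tag{1}$$

where $q$ runs over the points above $x$ for which $k(q)$ embeds in $k_v$ over $k$ [MR15, Theorem 2.16].

A rational point of $\mathbb P^1$ has approximation constant $1$ for $\mathcal O(1)$. This gives the following upper bound. Let $\varphi:\mathbb P^1\to X$ be a nonconstant $k$-morphism with $\varphi(\infty)=x$, and suppose every $\varphi^*u_i$ vanishes to order at least $m$ at $\infty$. Then

$$\alpha(\varphi(\mathbb P^1))\le \frac{\deg\varphi^*L}{m}.\tag{2}$$

## 3. Proof of Theorem A

We first prove a Liouville bound for $\alpha(X)$. A curve attaining it would give a solution of a Pell equation over its function field, and a norm obstruction excludes this. Chebyshev polynomials then give curves that come arbitrarily close to the bound.

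### 3.1. The surface

Choose a prime $p\equiv3\pmod4$ that is unramified in $k$. Neither $p$ nor $-p$ is a square in $k$. Choose $a\in k^*$ that is not a norm from $k(\sqrt{-p})$. For example, take an element of valuation one at a prime inert in this extension.

We may multiply $a$ by a square. First arrange that $a\ne-1$, and put $\nu=(1-a)/(1+a)$. Then $4\nu^2(1-\nu^2)$ lies in the square class of $a$. Replacing $a$ by this element, we have

$$a=4\nu^2(1-\nu^2).\tag{3}$$

Choose $d\in pa\,k^{*2}$ and put $K=k(\sqrt d)$. In $\operatorname{Br}k$ we have

$$(d,a)=(-p,a)+(-a,a)=(-p,a)\neq0.$$

Therefore

$$a\notin N_{K/k}(K^*),\tag{4}$$

and none of $a$, $d$, $d/a$ is a square.

Over $\mathbb Q$ we can take $p=3$, $\nu=2$, $a=-48$ and $d=-1$. Scaling $(t,y,z)$ by $(4,8,8)$ then gives the equation in the introduction.

Let $S\to\mathbb P^1$ be the Châtelet surface obtained by gluing the two hypersurfaces

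$$y^2-dz^2=t(t^2-a)w^2,\qquad Y^2-dZ^2=u(1-au^2)W^2$$

in $\mathbb A^1\times\mathbb P^2$, by means of $u=1/t$ and $(Y:Z:W)=(u^2y:u^2z:w)$. It is projective and geometrically rational. It is smooth because both cubic polynomials have simple roots.

Let $x$ be the point $u=Y=Z=0$. It is the only rational point on its fibre. In the chart $W=1$, the functions $Y,Z$ are local parameters at $x$, and

$$u\in\mathfrak m_x^2.\tag{5}$$

Let $X$ be the blow-up of $S$ at the degree two point $y=z=t^2-a=0$. We use the following divisors on $X$:

- $F$ is the fibre over a rational point of $\mathbb P^1$.
- $\Sigma$ is the divisor given by $w=0$ and $W=0$ in the two charts. It is a disjoint pair of conjugate sections.
- $G$ is the exceptional divisor.
- $A$ is the strict transform of the fibre $t^2=a$.

Neither $\Sigma$ nor $A$ has a rational point. The function $t^2-a=(y^2-dz^2)/t$ vanishes to order two at the blown-up point. Hence

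$$\operatorname{div}_0(t^2-a)=A+2G\sim2F.\tag{6}$$

The generic fibre of $S$ is a conic. Every fibre over a closed point is integral, since $d$ is not a square in $k(\sqrt a)$. So $\Sigma,F,G$ span $\operatorname{Pic}(X)\otimes\mathbb Q$.

Their intersection numbers are

$$F^2=F\cdot G=\Sigma\cdot G=0,\qquad \Sigma\cdot F=2,\qquad G^2=-2,\qquad\Sigma^2=-4.$$

For the last one, the function $y/w$ shows that $\Sigma+2F$ is equivalent to the curve $y=0$, which is disjoint from $\Sigma$. Adjunction on $F$, $\Sigma$ and $G$ now gives $-K_X\equiv\Sigma+2F-G$.

Write the ample divisor as $L\sim_{\mathbb Q}\rho\Sigma+bF-\eta G$. The numbers

$$L\cdot G=2\eta,\qquad L\cdot A=4(\rho-\eta),\qquad L\cdot\Sigma=2b-4\rho$$

are positive, so $b>2\rho>2\eta>0$. By (6),

$$L\sim_{\mathbb Q}\rho\,\Sigma+\frac\eta2A+(b-\eta)F,\tag{7}$$

and all three coefficients are positive. Put

$$\mu=2(b-\eta)=-K_X\cdot L.$$

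### 3.2. The lower bound

Since $\Sigma$ and $A$ have no rational points, their heights are bounded below on $X(k)$. Let $P\ne x$ be a rational point near $x$. Then $u(P)\neq0$, and (7) and (5) give

$$h_L(P)\ge(b-\eta)h(u(P))-O(1)\ge\mu\lambda(P)-O(1).$$

Thus $\alpha(X)\ge\mu$.

### 3.3. No curve attains the bound

Suppose that $\alpha(C)=\mu$ for an integral curve $C$, with normalization $\varphi:\mathbb P^1\to C$. Choose $q$ attaining the minimum in (1), and write $m,e,r$ for $m_q,e_q,r_q$.

The curve $C$ passes through $x$ and has infinitely many rational points. So it is contained neither in a fibre nor in $\Sigma$. We regard $t,y,z$ as functions on $\mathbb P^1$, with $w=1$. By (5), $t$ has a pole of order at least $2m$ at $q$. Therefore (7) gives

$$\mu rm=L\cdot C=\rho\,\Sigma\cdot C+\frac\eta2A\cdot C+(b-\eta)\deg t\ \ge\ \mu em.$$

Since $r\le e$, equality holds throughout. Thus $e\le2$, $A\cdot C=0$, and the polar divisor of $t$ is exactly $2mq$.

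By (6), the divisor of $t^2-a$ on $\mathbb P^1$ is $2(\varphi^*G-2mq)$. Hence

$$t^2-a=\delta f^2\tag{8}$$

for some $\delta\in k^*$ and some $f\in k(\mathbb P^1)$ with no poles outside $q$.

Over $\bar k$, the functions $t\pm\sqrt\delta f$ are regular outside $q$ and have product $a$. So they are units on the complement of $q$. They are nonconstant, since their sum is $2t$. The affine line has no nonconstant units, so $e=2$.

Put $\kappa=k(q)$. Choose a coordinate $s$ on $\mathbb P^1_\kappa$ whose zero and pole are the two points above $q$, normalized to equal $1$ at some $k$-point. The nontrivial automorphism of $\kappa/k$ sends $s$ to $1/s$. The two units are constant multiples of opposite powers of $s$, so

$$t=c\,s^{2m}+c's^{-2m},\qquad 4cc'=a.$$

Since $t$ is defined over $k$, the coefficients $c,c'$ are conjugate elements of $\kappa$. Thus

$$N_{\kappa/k}(c)=a/4.\tag{9}$$

On the other hand, (8) and the equation of $S$ give

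$$\delta t=(y/f)^2-d(z/f)^2.\tag{10}$$

We claim that $\delta c=y_0^2-dz_0^2$ for some $y_0,z_0\in\kappa$. If $d$ is a square in $\kappa$, this is automatic. Otherwise, expand (10) in $\kappa((1/s))$. The leading terms on the right cannot cancel, and comparing leading coefficients proves the claim.

So $\delta c$ is a norm from the $\kappa$-algebra $K\otimes_k\kappa$. By transitivity of norms, $N_{\kappa/k}(\delta c)=\delta^2a/4$ is a norm from $K$. This contradicts (4).

Hence $\alpha(C)>\mu$ for every curve $C$.

### 3.4. The bound is sharp

Call a polynomial over $k$ a *norm* if it equals $g^2-dh^2$ for polynomials $g,h$ over $k$. Products of norms are norms. Since $d$ is not a square, $g$ and $h$ have at most half the degree of $g^2-dh^2$.

**Lemma 1.** *There is a polynomial $T\in k[t]$ of degree $p^2$ such that $T(t)/t$ is a norm and $(T(t)^2-a)/(t^2-a)$ is a square in $k[t]$.*

*Proof.* Define twisted Chebyshev polynomials $D,U\in k[t]$ by

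$$\big(t+\sqrt{t^2-a}\big)^p=a^{(p-1)/2}\big(D(t)+U(t)\sqrt{t^2-a}\big).$$

Then $\deg D=p$. Multiplying by the conjugate identity gives

$$D^2-a=(t^2-a)U^2.\tag{11}$$

For $\zeta^p=1$, put $t_\zeta=\tfrac12\sqrt{-a}\,(\zeta-\zeta^{-1})$. These $p$ numbers are distinct because $p$ is odd. At $t=t_\zeta$, the two values of $t\pm\sqrt{t^2-a}$ are $\sqrt{-a}\,\zeta$ and $-\sqrt{-a}\,\zeta^{-1}$. Their $p$-th powers sum to zero. So the $t_\zeta$ are exactly the roots of $D$.

Let $\zeta\ne1$, and let $\sigma\in\operatorname{Gal}(\bar k/k)$ fix $t_\zeta$. Write $\sigma\sqrt{-a}=\epsilon\sqrt{-a}$ with $\epsilon=\pm1$. Then $\sigma\zeta=\zeta^\epsilon$. Since $p\equiv3\pmod 4$, the quadratic Gauss sum shows that $\sigma\sqrt{-p}=\epsilon\sqrt{-p}$. Hence $\sigma$ fixes $\sqrt{pa}$, and so $K\subseteq k(t_\zeta)$.

Every monic irreducible factor of $D(t)/t$ therefore splits over $K$ into two conjugate factors. Thus $D(t)=c\,tN(t)$, where $c\in k^*$ and $N$ is a norm. Put $T=D\circ D$. Then

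$$T(t)/t=c^2N(t)N(D(t))$$

is a norm. Applying (11) twice proves the second assertion. ∎

Put $\tau(s)=1-ds^2$, which is a norm. By (3), so is

$$\tau^2-a=(1-2\nu^2-ds^2)^2-d(2\nu s)^2.$$

For $j\ge1$, let $t_j=T^{\circ j}(\tau(s))$, of degree $n_j=2p^{2j}$. By Lemma 1 and induction, $t_j$ is a norm and

$$t_j^2-a=(\tau^2-a)f_j^2,\qquad f_j\in k[s],\quad\deg f_j=n_j-2.$$

Write $t_j(\tau^2-a)=y_j^2-dz_j^2$, where $y_j,z_j\in k[s]$ have degree at most $n_j/2+2$. Then

$$(t,y,z,w)=(t_j,\ f_jy_j,\ f_jz_j,\ 1)$$

satisfies the equation of $S$. It defines a morphism $\varphi_j:\mathbb P^1\to X$ with the following properties.

1. We have $\varphi_j(\infty)=x$, and the local parameters $Y=y/t^2$ and $Z=z/t^2$ vanish there to order at least $2n_j-3n_j/2=n_j/2$.
2. The image misses $\Sigma$, since finite values of $s$ map to the chart $w=1$.
3. We have $\deg\varphi_j^*F=n_j$.
4. We have $\deg\varphi_j^*G\ge n_j-2$, since $f_j$ divides the pullbacks of $y$, $z$ and $t^2-a$.

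By (2),

$$\alpha(X)\le\alpha(\varphi_j(\mathbb P^1))\le\frac{bn_j-\eta(n_j-2)}{n_j/2}=\mu+\frac{2\eta}{p^{2j}}.\tag{12}$$

Letting $j\to\infty$ proves that $\alpha(X)=\mu$.

Since $\alpha(X)$ is a lower limit, some sequence has approximation constant $\mu$. If infinitely many terms of such a sequence lay on a curve $C$, then $\alpha(C)\le\mu$, contrary to §3.3. So every such sequence is Zariski dense. This proves Theorem A. ∎

### 3.5. Higher dimensions

**Corollary 2.** *For each $n\ge2$ there are a smooth projective $n$-fold $X_n$ over $\mathbb Q$ and a rational point $x$ with the following property. For every $v$ and every ample $L$, the constant $\alpha(X_n)$ is finite and is attained by a Zariski dense sequence, but it is attained on no curve.*

*Proof.* Take $a=-48$ and $d=-1$. Repeat the construction of §3.1 with $y_1^2+\dots+y_n^2$ in place of $y^2+z^2$.

The generic fibre is a quadric of Picard rank one. For $n=3$ this holds because its discriminant is not a square in $\mathbb Q(t)$. Before the blow-up, all closed fibres are integral. So again $L\sim_{\mathbb Q}\rho\Sigma+bF-\eta G$. Restricting to the surface $X_2\subseteq X_n$ gives $b>2\rho>2\eta>0$ and $\alpha(X_n)\le\mu:=2(b-\eta)$.

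The argument of §3.2 is unchanged, and so is that of §3.3 up to (9). Since $a<0$, equation (9) shows that $\kappa$ is real and that $\delta c$ is negative in one real embedding. But the analogue of (10) expresses $\delta t$ as a sum of squares, so its leading coefficient $\delta c$ is totally positive. Thus no curve attains $\mu$.

For every $j_0$, the curves $\varphi_j(\mathbb P^1)$ with $j\ge j_0$ have dense union in $X_2$. Otherwise there would be only finitely many of them, and by (12) one would attain $\mu$. The group $\mathrm{SO}_n$ acts on $X_n$, preserving $x,\Sigma,F,G$. The translates of $X_2$ by $\mathrm{SO}_n(\mathbb Q)$ have dense union in $X_n$.

Enumerate the proper closed subsets $V_1,V_2,\dots$ of $X_n$. On a suitable translate of a suitable curve $\varphi_j(\mathbb P^1)$, we can choose a rational point $P_i\notin V_1\cup\dots\cup V_i$, distinct from the earlier ones, with

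$$\lambda(P_i)\ge i,\qquad h_L(P_i)\le(\mu+1/i)\lambda(P_i).$$

This is the required sequence. ∎

## 4. Proof of Theorem B

For cubics, McKinnon and Roth [MR16] and McKinnon [McK23] study the tangent hyperplane section by projecting from $x$. We do the same in higher degree, and we choose the tangent cone of the section to be a norm form. Units then give better approximations than any curve.

### 4.1. The hypersurface

Choose an extension $K/k$ of degree $n$ in which $v$ splits completely and whose Galois closure $M$ has group $S_n$. Such extensions exist by Hilbert irreducibility with weak approximation. Fix an embedding $M\subset k_v$.

Choose a basis $\omega_1,\dots,\omega_n$ of $K/k$. Let $\ell_1,\dots,\ell_n$ be the conjugates of the linear form $\sum\omega_iy_i$. They are linearly independent. Put

$$N(y)=\prod_i\ell_i(y),\qquad g(y)=\sum_iy_i^{n+1}.$$

Define $\xi\in k_v^n$ by $\ell_1(\xi)=1$ and $\ell_i(\xi)=0$ for $i>1$. After rescaling one basis element, we may assume that $g(\xi)\ne0$.

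In $\mathbb P^{n+1}$, with coordinates $(s:w:y)$, consider

$$X:\quad s^nw+w^{n+1}+g(y)+c\,sN(y)=0.$$

This hypersurface is smooth for $c=0$, and hence for all but finitely many $c$. Fix $c\in k^*$ for which it is smooth.

Let $x=(1:0:0)$. The tangent hyperplane section at $x$ is

$$Z:\quad w=0,\qquad c\,sN(y)=-g(y).$$

It is geometrically integral, because $g$ and $N$ are coprime. Projection to $y$ is a birational map $Z\dashrightarrow\mathbb P^{n-1}$, with inverse

$$\psi(y)=\big(-g(y):0:cN(y)\,y\big).$$

The functions $y_i/s$ are local parameters on $X$ at $x$, and

$$w/s\in\mathfrak m_{X,x}^{\,n},\qquad N(y)/s^n\in\mathfrak m_{Z,x}^{\,n+1}.\tag{13}$$

### 4.2. The approximation constant

For rational points near $x$ and outside $Z$, (13) gives

$$h(P)\ge n\lambda(P)-O(1).\tag{14}$$

For $P\in Z(k)\setminus\{x\}$ we have $N(y)\neq0$. So (13) gives $nh(P)\ge(n+1)\lambda(P)-O(1)$ near $x$. Hence $\alpha(X)\ge(n+1)/n$.

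For the reverse inequality, let $T$ be the norm-one torus of $K/k$. It is anisotropic, so $T(\mathbf A_k)/T(k)$ is compact. This is a form of Dirichlet's unit theorem [PR, Theorem 5.5].

Let $\beta\in k_v^*$ with $B=|\beta|_v\to\infty$. Consider the adelic point of $T$ equal to $(\beta,\beta^{-1},1,\dots,1)$ at $v$ and to $1$ elsewhere. It differs from an element of $T(k)$ by an element of a fixed compact set. The coordinates $y\in k^n$ of that rational element satisfy

$$N(y)=1,\qquad|\ell_1(y)|_v\asymp B,\qquad|\ell_i(y)|_v\ll1\quad(i>1),$$

$$\prod_{v'\ne v}\max(1,\|y\|_{v'})\ll1.$$

Here $\|\cdot\|$ denotes the maximum norm.

Thus $y/\ell_1(y)\to\xi$, so $\|y\|_v\asymp B$ and $|g(y)|_v\asymp B^{n+1}$. The point $P=\psi(y)=(-g(y):0:cy)$ satisfies

$$h(P)\le(n+1)\log B+O(1),\qquad\lambda(P)=n\log B+O(1).$$

Therefore $\alpha(X)=\alpha(Z)=(n+1)/n$.

### 4.3. Curves

Let $C$ be an integral curve with $\alpha(C)<\infty$. If $C\not\subset Z$, then $\alpha(C)\ge n\geq(n+1)/2$ by (14).

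Suppose that $C\subset Z$, and let $q$ be a point of its normalization above $x$. The section $N(y)$ of $\mathcal O(n)$ is nonzero on $C$, since $C(k)$ is infinite. By (13),

$$n\,(L\cdot C)\ge(n+1)m_qe_q.\tag{15}$$

Let $\theta\in k(q)^n\setminus\{0\}$ be the leading coefficient of the vector $y/s$ at $q$. The function $N(y/s)$ vanishes to order greater than $nm_q$, so $N(\theta)=0$. Thus $\{i:\ell_i(\theta)=0\}$ is a nonempty proper subset of $\{1,\dots,n\}$. It is stable under $\operatorname{Gal}(\bar k/k(q))$, and its $S_n$-orbit has at least $n$ elements. Hence $e_q\ge n$.

Now (15) gives $L\cdot C\ge(n+1)m_q$, and (1) gives $\alpha(C)\ge(n+1)/2$.

For equality, take a general $k$-line in $\mathbb P^{n-1}$. It avoids $N=g=0$ and meets $N=0$ transversally in one closed point, with residue field $K$. Its image under $\psi$ has degree $n+1$. The normalization of this image has a single closed point above $x$, with $m_q=1$ and $k(q)\cong K\subset k_v$. By (1), its approximation constant is $(n+1)/2$.

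### 4.4. Subvarieties that compute $\alpha(X)$

We use a consequence of the subspace theorem. Let $\mathcal S$ be a finite set of places of $M$, containing the archimedean ones, such that $\mathcal O_{\mathcal S}$ is a principal ideal domain. For $z\in(M^*)^r$, let $h(z)$ be its projective height relative to $M$, and put

$$\Delta(z)=\sum_{v'\notin\mathcal S}\ \sum_{i=1}^r\log\frac{\|z\|_{v'}}{|z_i|_{v'}}.$$

**Theorem** (Evertse [Ev, Theorem 1]). *Up to scaling, there are only finitely many $z\in(M^*)^r$ such that $\sum z_i=0$, no nonempty proper subsum vanishes, and $\Delta(z)\le\frac12h(z)$.*

To match Evertse's formulation, scale the $z_i$ to be coprime $\mathcal S$-integers and apply the product formula. It follows that every solution without a vanishing proper subsum satisfies

$$h(z)\le2\Delta(z)+O(1).\tag{16}$$

If $V\supseteq Z$, then $\alpha(V)=\alpha(X)$ by §4.2. Conversely, suppose that $\alpha(V)=(n+1)/n$ and $V\not\supseteq Z$. By (14), we may replace $V$ by $V\cap Z$. This has dimension at most $n-2$, so some nonzero form $\Phi(y)$ vanishes on it.

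Let $0<\varepsilon<1$. There is a sequence of points $P=(s:0:y)\in V(k)\setminus\{x\}$ tending to $x$ with

$$nh(P)-(n+1)\lambda(P)\le\varepsilon h(P).$$

All implied constants below are independent of $P$ and $\varepsilon$.

By the product formula, the terms $\log(\|(s,y)\|_{v'}^n/|N(y)|_{v'})$ sum to $nh(P)$ over all places $v'$ of $k$. By (13), the term at $v$ is at least $(n+1)\lambda(P)-O(1)$. Consequently

$$\sum_{v'\ne v}\log\frac{\|y\|_{v'}^n}{|N(y)|_{v'}}\le\varepsilon h(P)+O(1).\tag{17}$$

Choose $\mathcal S$ to contain the places above $v$, and large enough that the matrix of the $\ell_i$ lies in $\mathrm{GL}_n(\mathcal O_{\mathcal S})$. Put $z=(\ell_1(y),\dots,\ell_n(y))$. Since $P=\psi(y)$, we have $h(P)\ll h(z)+1$. Each term in (17) is bounded below, so we may discard finitely many of them. This gives

$$\Delta(z)\ll\varepsilon h(z)+1.$$

Write $\Phi(y)=0$ as a vanishing sum of monomial terms in $z$, and choose a minimal vanishing subsum. Its vector of terms $z'$ has at least two entries and satisfies $\Delta(z')\ll\Delta(z)+1$. By (16), the ratio of two of these terms has height $\ll\varepsilon h(z)+1$. Thus

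$$h\Big(\prod_i z_i^{a_i}\Big)\ll\varepsilon h(z)+1$$

for some nonzero integer vector $(a_i)$ with $\sum a_i=0$.

The Galois group permutes the $z_i$ as $S_n$ and preserves heights. Choose $i,j$ with $a_i\ne a_j$, and divide the monomial by its conjugate under the transposition $(i\,j)$. The quotient is $(z_i/z_j)^{a_i-a_j}$, so $h(z_i/z_j)\ll\varepsilon h(z)+1$. By conjugation, the same bound holds for every pair of indices. Therefore

$$h(z)\ll\varepsilon h(z)+1.$$

For small $\varepsilon$ this bounds $h(z)$, and hence $h(P)$. This contradicts Northcott's theorem and proves Theorem B. ∎

## 5. Proof of Theorem C

We construct a surface with many conjugate sheets through $x$. Rational points can approach $x$ along a single sheet, whereas a curve defined over $k$ must have branches on all of them.

**Lemma 3.** *Let $\theta\in k_v$. For every $0<\delta<1$ there is $s\in k$ with $|s-\theta|_v\le\delta$ and $h(s)\le\log(1/\delta)+O_\theta(1)$.*

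*Proof.* Compactness of $\mathbf A_k/k$ and the adelic Minkowski theorem show that, for every idele $\xi$ of sufficiently large norm,

$$\mathbf A_k=k+\{z:|z_{v'}|_{v'}\le|\xi_{v'}|_{v'}\text{ for all }v'\}.$$

See the proof of strong approximation in [Cas, §15]. Fix a place $v_0\ne v$. Choose such an idele with $\delta\ll|\xi_v|_v\le\delta$, with $|\xi_{v_0}|_{v_0}\asymp1/\delta$, and with all other components equal to $1$. Apply the decomposition to the adele equal to $\theta$ at $v$ and to $0$ elsewhere. ∎

### The threefold

Fix $e\ge2$. By weak approximation, choose monic irreducible polynomials $f,g$ over $k$, of degrees $e$ and $e+1$, having roots $\theta,\theta'\in k_v$ respectively. Their degrees are coprime. So

$$W=\{(s,t)\in\bar k^2:f(s)=g(t)=0\}$$

is a single Galois orbit of size $N=e(e+1)$.

Choose a linear form $\ell(s,t)$ over $k$ that is injective on $W$. Define $\psi:\mathbb A^2\to\mathbb A^3$ by

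$$(z_1,z_2,z_3)=\big(f(s),\ g(t),\ \ell f(s)+\ell^2g(t)\big).$$

The ring $k[s,t]$ is free of rank $N$ over $k[z_1,z_2]$. Let $\Phi\in k[z_1,z_2][z_3]$ be the characteristic polynomial of multiplication by $\ell f+\ell^2g$. Then $\Phi\circ\psi=0$.

At each $\omega\in W$, the functions $f,g$ are formal coordinates. Hence

$$\Phi=\prod_{\omega\in W}\big(z_3-\sigma_\omega(z_1,z_2)\big),$$

where $\sigma_\omega\in\bar k[[z_1,z_2]]$ has the form

$$\sigma_\omega=\ell(\omega)z_1+\ell(\omega)^2z_2+\text{higher order terms}.$$

So $\Phi$ vanishes to order $N$ at the origin, and its zero set has $N$ conjugate smooth formal sheets there. By the Vandermonde determinant, any three of their tangent planes meet only in $0$.

By resolution of singularities, there is a smooth projective compactification $X$ of $\mathbb A^3$ on which $(1:z_1:z_2)$ and $(1:\Phi)$ extend to morphisms to $\mathbb P^2$ and $\mathbb P^1$. Let $H$ and $F$ be the respective pullbacks of $\mathcal O(1)$. Let $A$ be very ample and let $x$ be the origin. For rational $\varepsilon>0$, the $\mathbb Q$-divisor

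$$L=H+F+\varepsilon A$$

is ample.

### Curves

Let $C$ be an integral curve with $\alpha(C)<\infty$, and let $q$ be a point of its normalization above $x$.

If $\Phi$ is not identically zero on $C$, then $F\cdot C\ge Nm_qe_q$.

Otherwise, each of the $e_q$ geometric branches belonging to $q$ lies on at least one sheet. It lies on at most two, because its leading coefficient is a nonzero vector in their tangent planes. The set of sheets that occur is Galois stable, so every sheet occurs. Thus $e_q\ge N/2$. On a sheet we have $z_3\in(z_1,z_2)$, so one of $z_1,z_2$ has order exactly $m_q$ at $q$. It follows that $H\cdot C\ge e_qm_q\ge Nm_q/2$.

The divisors $H,F,A$ are nef. In both cases, therefore, (1) gives

$$\alpha(C)\ge N/4.\tag{18}$$

### Rational points

By Lemma 3, choose $s,t\in k$ within $\delta$ of $\theta,\theta'$, each of height at most $\log(1/\delta)+O(1)$. Put $P=\psi(s,t)$. Then $P\ne x$, because $f(s)\neq0$. Since $\Phi(P)=0$, we have

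$$\lambda(P)\ge\log(1/\delta)-O(1),\qquad h_F(P)=O(1),$$

$$h_H(P)\le(2e+1)\log(1/\delta)+O(1).$$

On $\mathbb A^3$, the embedding defined by $A$ is given by polynomials with no common zero. So $h_A(P)\le c_A\log(1/\delta)+O(1)$ for some constant $c_A$.

Choose $\varepsilon$ with $\varepsilon c_A\le1$, and let $\delta\to0$. We obtain $\alpha(X)\le2e+2$. Also $\alpha(X)>0$, since $L$ is ample. Together with (18), this gives

$$\alpha(C)\ge\frac e8\,\alpha(X)\qquad\text{for every curve }C.$$

Take $e\ge8R$ and replace $L$ by an integral multiple. This proves Theorem C. ∎

## References

- **[Ca]** D. Castañeda Santos, *Rational approximations on smooth rational surfaces*, PhD thesis, University of Waterloo, 2019.
- **[Cas]** J. W. S. Cassels, Global fields, in *Algebraic Number Theory* (Cassels and Fröhlich, eds.), Academic Press, 1967.
- **[Ev]** J.-H. Evertse, On sums of $S$-units and linear recurrences, *Compositio Math.* 53 (1984), 225–244.
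- **[Hu]** Z. Huang, Rational approximations on toric varieties, arXiv:1809.02001.
- **[LMS]** B. Lehmann, D. McKinnon and M. Satriano, Approximating rational points on surfaces, *Proc. Amer. Math. Soc.* 153 (2025), 1903–1915.
- **[McK07]** D. McKinnon, A conjecture on rational approximations to rational points, *J. Algebraic Geom.* 16 (2007), 257–303.
- **[McK23]** D. McKinnon, Rational approximation on cubic hypersurfaces, arXiv:2310.01640.
- **[MMS]** C. Manon, D. McKinnon and M. Satriano, Curves of best approximation on wonderful varieties, arXiv:2504.05213.
- **[MR15]** D. McKinnon and M. Roth, Seshadri constants, Diophantine approximation, and Roth's theorem for arbitrary varieties, *Invent. Math.* 200 (2015), 513–583.
- **[MR16]** D. McKinnon and M. Roth, An analogue of Liouville's Theorem and an application to cubic surfaces, *Eur. J. Math.* 2 (2016), 929–959.
- **[MS]** D. McKinnon and M. Satriano, Approximating rational points on toric varieties, *Trans. Amer. Math. Soc.* 374 (2021), 3557–3577.
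- **[PR]** V. Platonov and A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
- **[Se]** J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, Vieweg, 1997.
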